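\documentclass[twoside]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\QT}{\overline{Q_T}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sg}{\varsigma}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}

\title{H\"older and weak solutions to non-monotone first-order mean field games through convex integration}
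\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the first-order mean field games system with a local coupling that is not increasing in the density. In dimension $d\geq2$, for the quadratic Hamiltonian and decreasing couplings of power type, we prove that solutions with a $C^{1,\alpha}$ value function and a positive $C^{0,\alpha}$ density exist for all smooth data, all exponents and all time horizons. These solutions are Nash equilibria in the usual sense, and they approximate any prescribed evolution of the population. In the same class, uniqueness fails for every smooth coupling that decreases somewhere, with the possible exception of the logarithm. In every dimension, and for more general Hamiltonians, we also obtain bounded weak solutions for two broad classes of couplings of mixed monotonicity. The proofs apply convex integration to the second order equation satisfied by the value function, which is hyperbolic where the coupling decreases.
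\end{abstract}

\noindent\textit{\small MSC: 35Q89, 49N80, 35L72, 35D30, 35A02.}

\noindent\textit{\small Keywords: focusing couplings; convex integration; quasilinear wave equations; Hamilton--Jacobi equations; non-uniqueness.}

\tableofcontents

\section{Introduction}

This paper addresses the solvability of the first-order mean field games (MFG) system
\begin{equation}\tag{MFG}\label{mfg}
\begin{cases}
-u_t+H(D_xu)=f(x,m) & \text{in }Q_T=\T\times(0,T),\\
m_t-\dv_x(mDH(D_xu))=0 & \text{in }Q_T,\\
m(x,0)=m_0(x),\quad u(x,T)=g(x,m(x,T)) & x\in\T,
\end{cases}
\end{equation}
when the local coupling $f$ is \emph{not} increasing in $m$. Here $\T=\R^d/\mathbb Z^d$, the Hamiltonian $H$ is strictly convex, and $m_0$ is a positive density. The model case is the focusing coupling $f=V(x)-m^r$, $r>0$, which describes players who are attracted to crowds.

MFG go back to Lasry and Lions \cite{LL,Lions} and to Huang, Malham\'e and Caines \cite{HMC}. The theory of \eqref{mfg} rests on monotonicity, which is used not only for uniqueness but also for existence. When $f$ is increasing, weak solutions were obtained by convex duality \cite{Ca,CG}, and more recently by monotone operator methods \cite{GU}. Lions observed that eliminating $m$ leads to an elliptic equation for $u$, and Mu\~noz \cite{Mu} used this to construct classical solutions when $f(\cdot,0)\equiv-\infty$; see \cite{CMP,Mu26} for later developments. Where $f$ decreases, the same equation is hyperbolic, and \eqref{mfg} becomes a boundary value problem in time for a quasilinear wave equation. We know of no general existence theorem in this regime, even for $f=-m$ and short horizons.

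We prove that equilibria nevertheless exist, that they can be taken H\"older continuous, and that the equilibrium conditions place essentially no restriction on the macroscopic motion of the population. The assumptions are listed in Section \ref{sec:setting}. Condition (F) covers $f=V(x)-a(x)m^r$ and $f=V(x)+a(x)m^{-r}$ for all $r>0$ and smooth $a>0$. In the first two theorems, the Hamilton--Jacobi equation and the boundary conditions hold at every point, and the continuity equation holds in the sense of distributions.

\begin{thm}\label{thm:holder}
Let $d\geq2$, $H(p)=\frac12|p|^2$, $\alpha=\frac1{2000}$ and $T>0$, and assume (M), (F) and (G). Then \eqref{mfg} has infinitely many solutions $(u,m)\in C^{1,\alpha}(\QT)\times C^{0,\alpha}(\QT)$ with $m>0$.

More precisely, let $m_T$ be any smooth positive probability density, let $\mu\in C([0,T],\mathcal P(\T))$ be any curve from $m_0$ to $m_T$, and let $\epsilon>0$. Then there is such a solution with
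\begin{equation}\label{approx}
m(\cdot,T)=m_T,\qquad \sup_{t\in[0,T]}\mathbf d_1(m(\cdot,t),\mu(t))<\epsilon .
\end{equation}
\end{thm}

In this class the Lasry--Lions computation is legitimate, so the density is unique if $f$ is strictly increasing and $g$ is non-decreasing. The next result is a near converse. In it, the total mass is not normalized.

\begin{thm}\label{thm:nonunique}
Let $d$, $H$ and $\alpha$ be as above, and let $f=f(m)$ be smooth on $(0,\infty)$. Assume that $f'<0$ somewhere, and that $f$ is not of the form $a-b\log m$. Then there is $m_*>0$ such that, for every $T>0$ and every $g=g(m)$, the system \eqref{mfg} with $m_0\equiv m_*$ has infinitely many solutions in $C^{1,\alpha}(\QT)\times C^{0,\alpha}(\QT)$. Their densities may be taken arbitrarily close to $m_*$ in the uniform norm.
\end{thm}

If the density is allowed to be discontinuous, the restrictions on the dimension, the Hamiltonian and the shape of $f$ can be relaxed. Weak solutions are defined in Section \ref{sec:weak}. Roughly, (F$_-$) asks only that $f$ eventually decrease to $-\infty$, and (F$_+$) is the strictly elliptic setting of \cite{Mu} with monotonicity dropped on a compact range of densities.

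\begin{thm}\label{thm:weak}
Let $d\geq1$ and $T>0$, and assume (M), (H) and (G).
\begin{enumerate}
\item[(i)] If (F$_-$) holds then, for all $m_T,\mu,\epsilon$ as in Theorem \ref{thm:holder}, there is a weak solution $(u,m)\in W^{1,\infty}(Q_T)\times L^\infty(Q_T)$ of \eqref{mfg} satisfying \eqref{approx}.
\item[(ii)] If (F$_+$) holds and $g=g(m)$ with $g'>0$, then \eqref{mfg} has a weak solution $(u,m)\in W^{1,\infty}(Q_T)\times L^\infty(Q_T)$.
\end{enumerate}
\end{thm}

The method is convex integration, which originates with Nash \cite{Nash} and was brought to fluid mechanics by De Lellis and Sz\'ekelyhidi \cite{DS1,DS2}. For fluids, the resulting solutions are often discarded on the grounds of an energy or entropy condition. The notion of Nash equilibrium contains no such condition: in Theorems \ref{thm:holder} and \ref{thm:nonunique}, each player minimizes a continuous cost over all paths (see Remark \ref{rem:nash}).

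The proof of Theorem \ref{thm:holder} starts from Lions' transformation, written as $\dv A(x,Du)=0$ in space-time. Any smooth evolution that is compatible with the data at $t=0$ and $t=T$ solves a weighted equation $\dv(\kappa A(x,Du))=0$, for a suitable scalar function $\kappa$. We bring $\kappa$ to $1$ by adding fast sound waves, whose quadratic terms shift the mean flux. The admissible size of each step does not depend on the size of the solution, and this is why no smallness assumption is needed.

The main obstacle is that a sound wave resonates with itself. This is the mechanism of shock formation, and it leaves an error as large as the one the wave was meant to remove. We therefore split each wave into many weak waves, travelling in slightly different directions, with integer frequencies on the characteristic cone. Waves with different directions do not resonate. The self-interactions add up to a quadratic exponential sum, which a good choice of phases makes uniformly small. This is where $d\geq2$ is needed.

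Non-monotone local couplings have mostly been studied in the presence of diffusion, where existence for $f=-m^r$ is known for subcritical $r$ \cite{CT} and can fail in the whole space for large $r$ \cite{CGh}. For the stationary first-order problem in one dimension, Gomes, Nurbekyan and Prazeres \cite{GNP} found discontinuous and non-unique solutions. Outside MFG, the closest results we know are those of Chen, Vasseur and Yu \cite{CVY}, on continuous solutions of one-dimensional systems satisfying a geometric condition, and of Giri and Kwon \cite{GK}, on continuous solutions of the isentropic Euler equations. The oscillations in \cite{GK} carry vorticity and are not available here.

Several ingredients are borrowed. The gluing of plane waves with frozen coefficients follows \cite{DS2}. Correctors for non-resonant interactions are standard in weakly nonlinear geometric optics \cite{HMR}, and the choice of phases is the argument of Salem and Zygmund \cite{SZ}. Section \ref{sec:weak} uses the Baire category method in the form of \cite{Ki,DS1}. The idea of starting from a classical solution of a monotone modification, used for Theorem \ref{thm:weak}(ii), comes from work on the Perona--Malik equation \cite{Zh,KY}.

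The paper is organized as follows. Section \ref{sec:setting} contains the hyperbolic formulation, the assumptions and the preliminary results. Section \ref{sec:defect} carries out one step of the construction. Section \ref{sec:holder} iterates it and proves Theorems \ref{thm:holder} and \ref{thm:nonunique}. Section \ref{sec:weak}, which is independent of the previous two except for a simple approximation, proves Theorem \ref{thm:weak}.

\begin{rem}
The exponent $\alpha$ has not been optimized. We do not decide whether classical solutions exist for all data, nor whether continuous ones do when $d=1$ or $f=-\log m$. Theorem \ref{thm:weak}(i) gives weak solutions in these last two cases.
\end{rem}

\subsection*{Notation}
We set $n=d+1$, $z=(x,t)$, $q=(p,s)\in\R^d\times\R$ and $\e=(0,\dots,0,1)\in\R^n$. The operators $D$ and $\dv$ act on $z$, while $D_x$ and $\dv_x$ act on $x$. For a matrix field, $(\dv\Omega)_a=\sum_b\partial_b\Omega_{ab}$, so $\dv\dv\Omega=0$ if $\Omega$ is antisymmetric. The set of probability measures $\mathcal P(\T)$ carries the Kantorovich--Rubinstein distance $\mathbf d_1$. Smooth means $C^\infty$.

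\section{Assumptions and general setting}\label{sec:setting}

\subsection{The MFG system as a hyperbolic problem}

Let $H(p)=\frac12|p|^2$ and $f_m<0$, and set
\[
\chi=-mf_m>0,\qquad \theta=\frac{m\chi_m}{\chi}.
\]
Let $\cD$ be the open set of those $(x,q)$ for which the equation $f(x,m)=-s+\frac12|p|^2$ has a solution $m=\mm(x,q)>0$. We regard $\theta$ and $c=\sqrt\chi$ as functions on $\cD$, through $m=\mm(x,q)$, and define
\[
S(x,q)=\begin{pmatrix}cI&-p\\0&1\end{pmatrix},\qquad P=\mm S,\qquad A=P\e=\mm\,(-p,1).
\]
A function $u\in C^1(\QT)$ with $(x,Du)\in\cD$, together with $m=\mm(x,Du)$, solves the two equations of \eqref{mfg} exactly when
\begin{equation}\label{wave}
\dv A(x,Du)=0 .
\end{equation}
The principal part of \eqref{wave} is a multiple of $(\partial_t-p\cdot D_x)^2-c^2\Delta_x$, so $c$ is the speed of sound.

A pair $(u,B)$, smooth on $\QT$, is \emph{admissible} if $(x,Du)\in\cD$ and $B:\QT\to\R^n$ satisfies $\dv B=0$. Given a positive Lipschitz function $\kappa$, called the \emph{weight}, the \emph{defect} of the pair is
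\[
E[u,B,\kappa]=\e-\big(\kappa P(x,Du)\big)^{-1}B .
\]
It vanishes if and only if $B=\kappa A(x,Du)$.

\subsection{Assumptions}

Below, $C_0\geq1$ is a fixed constant. The three conditions on $f$ are alternatives.
\begin{enumerate}
\item[(M)] $m_0$ is a smooth, strictly positive probability density.
\item[(H)] $H$ is smooth, $C_0^{-1}I\leq D^2H\leq C_0I$, $DH(p)\cdot p\geq2H(p)-C_0$, and $|D^3H(p)|\leq C_0(1+|p|)^{-1}$.
\item[(G)] $g$ is smooth on $\T\times(0,\infty)$. No monotonicity is required.
\item[(F)] $f$ is smooth on $\T\times(0,\infty)$, $f_m<0$, and
\[
C_0^{-1}\leq|\theta|\leq C_0,\qquad |m\theta_m|\leq C_0 .
\]
\item[(F$_-$)] $f:\T\times[0,\infty)\to(-\infty,\infty]$ is continuous, and finite for $m>0$. There is $M_0>0$ such that each $f(x,\cdot)$ is strictly decreasing on $[M_0,\infty)$ and tends to $-\infty$.
\item[(F$_+$)] $f=V(x)+F(m)$, with $V$ smooth and $F$ smooth on $(0,\infty)$. The critical points of $F$ are non-degenerate, $F(0^+)=-\infty$, and $\liminf_{m\to\infty}mF'(m)>0$. Outside a compact subset of $(0,\infty)$, $F'>0$ and $|mF''|\leq C_0F'$.
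\end{enumerate}
Under (F), $\theta$ has a constant sign, which we denote by $\sg\in\{1,-1\}$. Integrating $m\chi_m=\theta\chi$ shows that
\begin{equation}\label{range}
f(x,\infty)=-\infty\ \text{ if }\sg=1,\qquad f(x,0^+)=+\infty\ \text{ if }\sg=-1 .
\end{equation}

\begin{rem}\label{rem:nash}
Let $(u,m)$ be a solution as in Theorem \ref{thm:holder} or \ref{thm:nonunique}. Since $u\in C^1$, the chain rule gives, for every absolutely continuous path $\gamma$,
\[
u(\gamma(0),0)\leq\int_0^T\Big(\tfrac12|\dot\gamma|^2+f(\gamma,m(\gamma,t))\Big)dt+g\big(\gamma(T),m(\gamma(T),T)\big),
\]
with equality if and only if $\dot\gamma=-D_xu(\gamma,t)$. By the superposition principle \cite[Thm.~8.2.1]{AGS}, a solution of the continuity equation with a bounded velocity field is the family of time marginals of a measure carried by integral curves of that field. Thus $m$ is generated by a population in which every player follows an optimal path.
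\end{rem}

\subsection{Preliminary results}

The following special case of \cite[Thm.~1.1]{Mu} is used only for Theorem \ref{thm:weak}(ii).

\begin{thm}\label{thm:munoz}
Assume (M) and (H). Let $g=g(m)$ be smooth with $g'>0$, and let $f=V(x)+\tilde F(m)$, where $V$ and $\tilde F$ are smooth, $\tilde F'>0$, $\tilde F(0^+)=-\infty$, $\liminf_{m\to\infty}m\tilde F'>0$, and $m\tilde F''/\tilde F'$ is bounded. Then \eqref{mfg} has a solution $(u,m)\in C^3(\QT)\times C^2(\QT)$ with $m>0$.
\end{thm}

We also need an elementary estimate of Salem--Zygmund type.

\begin{lem}\label{lem:SZ}
If $M\in\mathbb N$ is large, depending on $n$, there are signs $\varepsilon_r=\pm1$ such that
\[
\Big|\sum_{\iota M<r\leq(\iota+1)M}\varepsilon_r\exp\big(i(ar^2+br)\big)\Big|\leq M^{2/3}\qquad\text{for all }a,b\in\R,\ \iota\in\{1,\dots,2^n\}.
\]
\end{lem}

\begin{proof}
Take independent uniform signs. For fixed $(a,b,\iota)$, Hoeffding's inequality shows that the real and imaginary parts of the sum each exceed $4\sqrt{M\log M}$ in absolute value with probability at most $2M^{-8}$. A grid of mesh $M^{-3}$ in $[0,2\pi]^2$ has $O(M^6)$ points, so some choice of signs avoids all these events on the grid. The sums are $2\pi$-periodic in $a$ and $b$, with gradient $O(M^3)$. Hence they are $O(\sqrt{M\log M})$ everywhere.
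\end{proof}

\section{Reduction of the defect}\label{sec:defect}

In this section and the next, $d\geq2$, $H(p)=\frac12|p|^2$, and (F) holds. Constants in $O(\cdot)$ depend only on $d$ and $C_0$.

\subsection{Expansion of the flux}

For $Y=(y,\tau)\in\R^d\times\R$, set $JY=(-y,\tau)$, and let $\cQ_\theta$ be the symmetric bilinear map with
\[
\cQ_\theta(Y,Y)=\Big(-\tau y,\ \tfrac12(1-\theta)\tau^2-\tfrac12|y|^2\Big).
\]
In particular,
\begin{equation}\label{Qnull}
\cQ_\theta\big((\omega,1),(\omega,1)\big)=-(\omega,\theta/2)\qquad\text{if }|\omega|=1 .
\end{equation}
The point of the next lemma is that its constants do not depend on $(x,q)$.

\begin{lem}\label{lem:normal}
There is $r_0=r_0(C_0)>0$ with the following property. Let $(x,q)\in\cD$, $|Y|\leq r_0$, and $q'=q+c^2S^{-T}Y$, where $c,S,\theta$ are evaluated at $(x,q)$. Then $(x,q')\in\cD$, $p'=p+cy$, and $P(x,q')=P(x,q)\Gamma$, where
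\[
\log\frac{\mm(x,q')}{\mm(x,q)}=O(|Y|),\qquad \Gamma=I+O(|Y|),\qquad \Gamma\e=\e+JY+\cQ_\theta(Y,Y)+O(|Y|^3).
\]
\end{lem}

\begin{proof}
We have $p'=p+cy$ and $s'=s+c^2\tau+cp\cdot y$. Hence
\[
-s'+\tfrac12|p'|^2=-s+\tfrac12|p|^2-c^2\varrho,\qquad \varrho=\tau-\tfrac12|y|^2 .
\]
Write $m=\mm(x,q)$ and $\Phi(b)=c^{-2}\big(f(x,m)-f(x,m\exp b)\big)$. Then $\Phi'(b)=\chi(x,m\exp b)/\chi(x,m)$, so $\Phi(0)=0$, $\Phi'(0)=1$ and $\Phi''(0)=\theta$. By (F), the functions $\Phi'$, $1/\Phi'$, $\Phi''$, $\Phi'''$ are $O(1)$ on $[-1,1]$. For small $\varrho$, the equation $\Phi(b)=\varrho$ therefore has a solution $b=\varrho-\frac12\theta\varrho^2+O(|\varrho|^3)$. It follows that $(x,q')\in\cD$, and that
\[
\frac{\mm(x,q')}{m}=\exp b=1+\varrho+\tfrac12(1-\theta)\varrho^2+O(|\varrho|^3).
\]
Direct multiplication gives
\[
\Gamma=\exp(b)\begin{pmatrix}\sqrt{\Phi'(b)}\,I&-y\\0&1\end{pmatrix},\qquad \Gamma\e=\exp(b)\,(-y,1),
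\]
and the stated expansions follow.
\end{proof}

Let $\omega_1,\dots,\omega_{2d}$ be the coordinate vectors of $\R^d$ and their opposites, and define the cone
\[
\mathcal C=\Big\{E=(E',E_n)\in\R^d\times\R:\ |E'|\leq\frac{\sg E_n}{dC_0}\Big\}.
\]
For every value $\theta$ allowed by (F), each $E\in\mathcal C$ can be decomposed as
\begin{equation}\label{decomp}
E=\sum_{l=1}^{2d}\beta_l\,(\omega_l,\theta/2),\qquad 0\leq\beta_l:=\frac{E_n}{d\theta}+\frac{E'\cdot\omega_l}{2}=O(|E|).
\end{equation}
By \eqref{Qnull}, these are defects that sound waves can absorb.

\subsection{The perturbation}

\begin{prop}\label{prop:step}
There exist $\delta_*=\delta_*(d,C_0)\in(0,1)$ and, for each $K\geq1$, a constant $C_K>4\sqrt n$, depending also on $f$, with the following property. Let $(u,B)$ be admissible, let $\kappa$ be a weight, and set $E=E[u,B,\kappa]$. Assume that, on $\QT$ and for some $\Lambda\geq1$,
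\[
|Du|,\ \mm(x,Du)^{\pm1},\ \kappa^{\pm1}\leq K,\qquad \Lip(Du),\Lip(B),\Lip(\kappa)\leq\Lambda,\qquad E\in\mathcal C,\quad |E|\leq\delta\leq\delta_* .
\]
Let $\ell^{-1}\geq C_K\Lambda\delta^{-3}$ be an even integer such that the closed $\sqrt n\,\ell$-neighborhood of $\supp E$ is contained in $Q_T$. Then there are a smooth function $w$ and a smooth antisymmetric matrix field $\Omega$, supported in this neighborhood, such that $(u',B')=(u+w,B+\dv\Omega)$ is admissible and
\begin{gather}
|E[u',B',\kappa]|\leq\delta^{41/40},\label{s1}\\
\Big|\log\frac{\mm(x,Du')}{\mm(x,Du)}\Big|+\frac{|D_xw|}{c(x,Du)}\leq\delta^{1/3},\label{s2}\\
|w|+|\Omega|\leq C_K\ell,\qquad |Dw|+|\dv\Omega|\leq C_K\delta^{1/3},\qquad \Lip(Dw)+\Lip(\dv\Omega)\leq C_K\delta^{-3}\ell^{-1}.\label{s3}
\end{gather}
\end{prop}

\begin{proof}
We write $O_K(\cdot)$ when the constant may also depend on $K$ and $f$. Along $(x,Du)$, the functions $S^{\pm1}$, $P^{\pm1}$, $c^{\pm1}$, $\theta$, $\kappa^{\pm1}$ and $E$ are $O_K(1)$, and their Lipschitz constants are $O_K(\Lambda)$. Set
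\[
M=\lceil\delta^{-1/12}\rceil,\qquad \lambda=C_1\delta^{-2}\ell^{-1},
\]
and assume $\ell^{-1}\geq C_1\Lambda\delta^{-3}$. For small $\delta_*$, $M$ is large and $M^2\leq\delta^{-1}$. We take $C_1$ so large, depending on $K$ and $f$, that each of the finitely many errors of the form
\begin{equation}\label{locerr}
O_K\Big(M^2\Lambda\ell+\frac1{\lambda\ell}\Big)
\end{equation}
below is at most $\delta^2$. The constant $C_K\geq C_1$ is fixed at the end.

\textbf{Step 1. Localization.} Take $\psi\in C_c^\infty((-1,1)^n)$ with $\sum_{j\in\mathbb Z^n}\psi^2(\cdot-j)=1$. Let $z_j=\ell j$ run over the corresponding grid in $\T\times\R$, and set $\psi_j(z)=\psi((z-z_j)/\ell)$. Since $\ell^{-1}$ is even, the parities of the coordinates of $j$ split the grid into classes $\iota(j)\in\{1,\dots,2^n\}$. Distinct cutoffs in the same class have disjoint supports.

We keep only those $j$ for which $z_j\in Q_T$ and $E(z_j)\neq0$, and we write $E_j,S_j,P_j,c_j,\theta_j,\kappa_j$ for the values at $z_j$. The extension of $E$ by zero is Lipschitz, so \eqref{decomp} gives
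\begin{equation}\label{freeze}
E=\sum_j\psi_j^2E_j+O_K(\Lambda\ell),\qquad E_j=\sum_l\beta_{j,l}\,(\omega_l,\theta_j/2),\qquad 0\leq\beta_{j,l}=O(\delta).
\end{equation}

\textbf{Step 2. The waves.} Since $d\geq2$, we may fix for each $l$ a coordinate vector $\omega_l^\perp$ orthogonal to $\omega_l$. An \emph{index} is a triple $I=(j,l,r)$, where $r$ is an integer with $\iota(j)M<r\leq(\iota(j)+1)M$. With the signs of Lemma \ref{lem:SZ}, define
\begin{gather*}
\xi_I=\big((r^2-1)\omega_l+2r\omega_l^\perp,\ r^2+1\big)\in\mathbb Z^n,\qquad \hat\xi_I=\frac{\xi_I}{r^2+1},\qquad \gamma_I=\Big(\frac{2\beta_{j,l}}{M}\Big)^{1/2},\\
k_I=S_j^{-T}\xi_I,\qquad \varphi_I(z)=\lambda k_I\cdot(z-z_j)+\tfrac\pi4(1-\varepsilon_r)\quad\text{near }\supp\psi_j .
\end{gather*}
Then $J\xi_I\cdot\xi_I=0$, $|\xi_I|=O(M^2)$, and $\hat\xi_I=(\omega_I,1)$ with $|\omega_I|=1$ and $\omega_I=\omega_l+O(1/M)$.

For fixed $j,l,z$, the quantity $2\lambda k_I\cdot(z-z_j)$ is a quadratic polynomial in $r$. Lemma \ref{lem:SZ} therefore yields
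\begin{equation}\label{flat}
\Big|\frac1M\sum_r\cos2\varphi_{(j,l,r)}\Big|\leq M^{-1/3}.
\end{equation}

Suppose that $I\neq I'$ and that $\supp\psi_j$ meets $\supp\psi_{j'}$. Then $(l,r)\neq(l',r')$, because either $j=j'$ or $\iota(j)\neq\iota(j')$. It follows that $\omega_I\neq\omega_{I'}$, so that $J\xi_I\cdot\xi_{I'}$ is a positive integer. Consequently,
\begin{equation}\label{nonres}
|J\zeta\cdot\zeta|\geq2\qquad\text{for }\zeta=\xi_I\pm\xi_{I'} .
\end{equation}

\textbf{Step 3. The correctors.} A \emph{mode} $\nu$ is either an index $I$, or a triple $(I,I',\pm)$ with $I,I'$ as in \eqref{nonres}, each unordered pair being listed in one order only. In both cases, $j$ denotes the first entry of $I$. For $\nu=I$, set
\[
\psi_\nu=\psi_j,\qquad(\zeta_\nu,k_\nu,\varphi_\nu)=(\xi_I,k_I,\varphi_I),\qquad a_\nu=\frac{\gamma_I}{r^2+1},\qquad X_\nu=a_\nu J\zeta_\nu .
\]
For $\nu=(I,I',\pm)$, set $\psi_\nu=\psi_j\psi_{j'}$, $(\zeta_\nu,k_\nu,\varphi_\nu)=(\xi_I,k_I,\varphi_I)\pm(\xi_{I'},k_{I'},\varphi_{I'})$, and
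\[
G_\nu=\gamma_I\gamma_{I'}\cQ_{\theta_j}(\hat\xi_I,\hat\xi_{I'}),\qquad a_\nu=-\frac{G_\nu\cdot\zeta_\nu}{J\zeta_\nu\cdot\zeta_\nu},\qquad X_\nu=G_\nu+a_\nu J\zeta_\nu .
\]
For every mode, $D\varphi_\nu=\lambda k_\nu$, $1\leq|\zeta_\nu|=O(M^2)$, and $X_\nu\cdot\zeta_\nu=0$.

At a given point, $O(M)$ modes of the first kind are active, each with $|a_\nu\zeta_\nu|+|X_\nu|=O(\sqrt{\delta/M})$. There are $O(M^2)$ active modes of the second kind, and by \eqref{nonres} each has $|a_\nu\zeta_\nu|+|X_\nu|=O(\delta M^3)$. Thus
\begin{equation}\label{sizes}
\sum_{\nu\text{ active}}\big(|a_\nu\zeta_\nu|+|X_\nu|\big)=
\begin{cases}O(\sqrt{\delta M})=O(\delta^{11/24})&\text{for the first kind},\\ O(\delta M^5)=O(\delta^{14/24})&\text{for the second kind}.\end{cases}
\end{equation}
Define
\[
Y_*=\sum_\nu\psi_\nu a_\nu\zeta_\nu\cos\varphi_\nu,\qquad X_*=\sum_\nu\psi_\nu X_\nu\cos\varphi_\nu,
\]
and let $Y_1=\sum_I\psi_j\gamma_I\hat\xi_I\cos\varphi_I$ be the part of $Y_*$ of the first kind.

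We expand $\cQ_\theta(Y_1,Y_1)$, with $\theta=\theta(x,Du(z))$. Up to an error $O_K(\Lambda\ell)$ from replacing $\theta$ by $\theta_j$, the off-diagonal terms equal the sum of $\psi_\nu G_\nu\cos\varphi_\nu$ over the modes of the second kind. By \eqref{Qnull}, \eqref{flat} and \eqref{freeze}, the diagonal terms are
\begin{align*}
\frac12\sum_I\psi_j^2\gamma_I^2\,\cQ_\theta(\hat\xi_I,\hat\xi_I)(1+\cos2\varphi_I)
&=-\sum_{j,l}\psi_j^2\beta_{j,l}\,(\omega_l,\theta/2)\Big(1+\frac1M\sum_r\cos2\varphi_I\Big)+O(\delta/M)\\
&=-E+O(\delta M^{-1/3})+O_K(\Lambda\ell).
\end{align*}
Moreover, $\cQ_\theta(Y_*,Y_*)-\cQ_\theta(Y_1,Y_1)=O(\delta^{25/24})$, by \eqref{sizes}. Since $\delta M^{-1/3}\leq\delta^{37/36}$, the definition of $X_\nu$ gives
\begin{equation}\label{algebra}
JY_*+\cQ_\theta(Y_*,Y_*)=X_*-E+O(\delta^{37/36}).
\end{equation}

\textbf{Step 4. The new pair.} On $\supp\psi_\nu$, we have
\begin{equation}\label{kzeta}
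S^Tk_\nu=\zeta_\nu+O_K(M^2\Lambda\ell),\qquad S_j^Tk_\nu=\zeta_\nu+O_K(M^2\Lambda\ell).
\end{equation}
In particular, $|k_\nu|^{-1}=O_K(1)$ and $|k_\nu|=O_K(|\zeta_\nu|)$. Let $Z_\nu$ be the orthogonal projection of $\kappa_jP_jX_\nu$ onto $k_\nu^\perp$. Since $X_\nu\cdot\zeta_\nu=0$, \eqref{kzeta} shows that $P_jX_\nu\cdot k_\nu=O_K(M^2\Lambda\ell|X_\nu|)$, and hence
\[
Z_\nu=\kappa_jP_jX_\nu+O_K(M^2\Lambda\ell|X_\nu|).
\]
We now define
\[
w=\frac1\lambda\sum_\nu c_j^2a_\nu\psi_\nu\sin\varphi_\nu,\qquad
\Omega=\frac1\lambda\sum_\nu\frac{Z_\nu\otimes k_\nu-k_\nu\otimes Z_\nu}{|k_\nu|^2}\,\psi_\nu\sin\varphi_\nu .
\]
These have the required support. By \eqref{sizes}, the terms in which a derivative falls on a cutoff are $O_K(1/(\lambda\ell))$, so
\[
Dw=\sum_\nu c_j^2a_\nu\psi_\nu k_\nu\cos\varphi_\nu+O_K\Big(\frac1{\lambda\ell}\Big),\qquad \dv\Omega=\sum_\nu\psi_\nu Z_\nu\cos\varphi_\nu+O_K\Big(\frac1{\lambda\ell}\Big).
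\]
Set $Y=c^{-2}S^TDw$. Comparing the frozen coefficients with their values at $z$, and recalling \eqref{locerr}, we obtain
\begin{equation}\label{realize}
|Y-Y_*|\leq\delta^2,\qquad |(\kappa P)^{-1}\dv\Omega-X_*|\leq\delta^2 .
\end{equation}

In particular, $|Y|=O(\delta^{11/24})$. For small $\delta_*$, Lemma \ref{lem:normal} applies with $q=Du$ and $q'=Du'$. It shows that $(u',B')$ is admissible and that \eqref{s2} holds. Together with \eqref{algebra} and \eqref{realize}, it also gives
\[
\Gamma\e=\e-E+X_*+O(\delta^{37/36})=(\kappa P)^{-1}B'+O(\delta^{37/36}).
\]
Therefore,
\[
E[u',B',\kappa]=\Gamma^{-1}\big(\Gamma\e-(\kappa P)^{-1}B'\big)=O(\delta^{37/36}).
\]
This constant depends only on $d$ and $C_0$, so \eqref{s1} holds for small $\delta_*$. Finally, \eqref{sizes} implies
\[
|w|+|\Omega|=O_K(\lambda^{-1}),\qquad |Dw|+|\dv\Omega|=O_K(\delta^{11/24}),\qquad |D^2w|+|D\dv\Omega|=O_K(\lambda M^2),
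\]
which is \eqref{s3} for a suitable $C_K$.
\end{proof}

\section{H\"older solutions}\label{sec:holder}

A \emph{subsolution} is an admissible pair $(u_0,B_0)$ such that
\begin{equation}\label{subsol}
B_0=\exp(-\sg h)\,A(x,Du_0),\qquad\text{where }h\in C^\infty(\QT),\quad h\geq0,\quad h=0\text{ on }\partial Q_T .
\end{equation}
We call $\bar m=B_0\cdot\e$ its density. The next result turns any subsolution into a solution, however large $h$ may be.

\begin{prop}\label{prop:iterate}
Let $(u_0,B_0)$ be a subsolution, and let $\epsilon>0$. There is a solution $u\in C^{1,\alpha}(\QT)$ of \eqref{wave}, with $\alpha=\frac1{2000}$, such that $m=\mm(x,Du)$ is positive, belongs to $C^{0,\alpha}(\QT)$, and satisfies
\[
(u,m)=(u_0,\bar m)\text{ on }\partial Q_T,\qquad \sup_{t\in[0,T]}\ \sup_{\Lip(\phi)\leq1}\int_{\T}(m-\bar m)(x,t)\,\phi(x)\,dx\leq\epsilon .
\]
If $\max h$ is small enough, depending only on $\epsilon$, $d$ and $C_0$, one can also arrange that $|\log(m/\bar m)|\leq\epsilon$.
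\end{prop}

\begin{proof}
\textbf{Step 1. Parameters.} Fix $\delta\leq\delta_*$, small in terms of $d$ and $C_0$. Let
\[
\delta_k=\delta\ \text{ for }0\leq k\leq k_0,\qquad \delta_{k+1}=\delta_k^{81/80}\ \text{ for }k\geq k_0,\qquad L_k=\frac12\sum_{i\geq k}\delta_i,
\]
where $k_0$ is so large that $L_0\geq\max h$. Set $h_k=\min(h,L_k)$ and $\kappa_k=\exp(-\sg h_k)$. Then $h_0=h$, and $\kappa_k\to1$ uniformly.

The pairs $(u_k,B_k)$ will be obtained from Proposition \ref{prop:step} with $\delta_k$ in place of $\delta$. Since $\Sigma=\sum_k\delta_k^{1/3}<\infty$, \eqref{s2} bounds $\log\mm(x,Du_k)$ uniformly in $k$. It then bounds $c(x,Du_k)$ and $D_xu_k$, and hence also $\partial_tu_k=\frac12|D_xu_k|^2-f(x,\mm(x,Du_k))$. We may thus fix in advance one $K$ that serves at every step, depending only on the subsolution, $f$ and $\Sigma$.

Let $\Lambda_0\geq1$ be any number that bounds the Lipschitz constants of $Du_0$, $B_0$, $h$ and all the $\kappa_k$. Define $\Lambda_{k+1}=3C_K^2\delta_k^{-6}\Lambda_k$, and let $\ell_k^{-1}$ be the least even integer not smaller than $C_K\Lambda_k\delta_k^{-3}$.

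\textbf{Step 2. Induction.} We construct admissible pairs such that $R_k=E[u_k,B_k,\kappa_k]$ and $(u_k,B_k)$ satisfy
\begin{equation}\label{ind}
|R_k|\leq\delta^{1/80}\delta_k,\qquad \Lip(Du_k),\Lip(B_k)\leq\Lambda_k,\qquad (u_k,B_k)=(u_0,B_0)\ \text{ near }\{h\leq L_k-\delta_k/4\}.
\end{equation}
This holds for $k=0$, since $R_0=0$. Assume it for some $k$, and set $\Delta=h_k-h_{k+1}\in[0,\delta_k/2]$. Then
\[
E:=E[u_k,B_k,\kappa_{k+1}]=\big(1-\exp(-\sg\Delta)\big)\e+\exp(-\sg\Delta)R_k,
\qquad \frac\Delta2\leq\sg\big(1-\exp(-\sg\Delta)\big)\leq\frac{3\Delta}2 .
\]
By the last condition in \eqref{ind}, $R_k$ vanishes on $\{h\leq L_k-\delta_k/4\}$. Outside this set, $\Delta\geq\delta_k/4$, while $|R_k|\leq\delta^{1/80}\delta_k$. For small $\delta$, it follows that
\[
E\in\mathcal C,\qquad |E|\leq\delta_k,\qquad \supp E\subset\{h\geq L_{k+1}\}.
\]
Furthermore, $\sqrt n\,\ell_k\Lip(h)<\delta_k^3/4\leq\delta_{k+1}/4$. Hence $h>L_{k+1}-\delta_{k+1}/4>0$ on the closed $\sqrt n\,\ell_k$-neighborhood of $\supp E$. In particular, this neighborhood does not reach $\partial Q_T$.

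Proposition \ref{prop:step} now gives $(u_{k+1},B_{k+1})=(u_k+w_k,B_k+\dv\Omega_k)$, with
\[
|R_{k+1}|\leq\delta_k^{41/40}\leq\delta^{1/80}\delta_{k+1}.
\]
The second condition in \eqref{ind} follows from \eqref{s3}, and the third from the location of the supports.

\textbf{Step 3. Convergence.} For $k\geq k_0$, we have $\sum_{i=k_0}^k\log(1/\delta_i)\leq81\log(1/\delta_k)$. Since $\delta_k$ decays faster than any geometric sequence, $\Lambda_{k+1}\leq C\delta_k^{-487}$ with $C$ independent of $k$. Interpolating in \eqref{s3},
\[
\|Dw_k\|_{C^{0,\alpha}}+\|\dv\Omega_k\|_{C^{0,\alpha}}\leq C\delta_k^{(1-\alpha)/3-487\alpha}.
\]
The exponent is positive for $\alpha=\frac1{2000}$. Thus $(u_k,B_k)$ converges in $C^{1,\alpha}\times C^{0,\alpha}$ to a pair $(u,B)$, with $\dv B=0$ and $(x,Du)$ in a compact subset of $\cD$. As $R_k\to0$ and $\kappa_k\to1$, we have $B=A(x,Du)$. So $u$ solves \eqref{wave}, and $m=B\cdot\e$. By \eqref{ind}, $(u,B)=(u_0,B_0)$ on $\partial Q_T$.

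Each $\Omega_k$ is antisymmetric, so the last component of $\dv\Omega_k$ is the spatial divergence of a vector field bounded by $C_K\ell_k$. Since $\sum_k\ell_k\leq2/\Lambda_0$, it follows that
\[
\int_{\T}(m-\bar m)(x,t)\,\phi(x)\,dx\leq\frac{2C_K}{\Lambda_0}\Lip(\phi).
\]
Here $K$ does not depend on $\Lambda_0$, which may be taken as large as we wish.

Finally, if $\max h\leq\delta/2$, we may take $k_0=0$. Then $|\log(m/\bar m)|\leq\delta/2+\Sigma$ by \eqref{subsol} and \eqref{s2}, and the right-hand side tends to zero with $\delta$.
\end{proof}

It remains to construct subsolutions.

\begin{lem}\label{lem:subsol}
Let $m_0,m_T,\mu,\epsilon$ be as in Theorem \ref{thm:holder}, and let $G_0,G_T\in C^\infty(\T)$. There is a subsolution $(u_0,B_0)$ whose density is a smooth curve of probability densities from $m_0$ to $m_T$, such that
\[
\sup_t\mathbf d_1(\bar m(\cdot,t),\mu(t))<\epsilon,\qquad D_xu_0(\cdot,0)=D_xG_0,\qquad u_0(\cdot,T)=G_T .
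\]
\end{lem}

\begin{proof}
For $b\in\{0,T\}$, set
\[
v^b(x,t)=G_b(x)+(t-b)\Big(\tfrac12|D_xG_b|^2-f(x,m_b(x))\Big),
\]
and let $\rho^b$ solve the linear equation $\rho_t=\dv_x(\rho D_xv^b)$ with $\rho(\cdot,b)=m_b$. It is smooth and positive, and has unit mass.

Take a smooth partition of unity $\eta_0,\dots,\eta_N$ on $[0,T]$, with short supports, such that $\eta_0=1$ near $0$ and $\eta_N=1$ near $T$. For $0<i<N$, take a smooth positive probability density $\rho_i$ close to $\mu(t_i)$, for some $t_i\in\supp\eta_i$. Set
\begin{equation}\label{mbar}
\bar m=\eta_0\rho^0+\sum_{0<i<N}\eta_i\rho_i+\eta_N\rho^T .
\end{equation}
By the convexity of $\mathbf d_1$ and the uniform continuity of $\mu$, this curve is as close to $\mu$ as we wish.

For each $t$, solve $\dv_x(\bar mD_xv)=\bar m_t$ on $\T$. The solution with zero mean is smooth in $(x,t)$, and near $t=b$ it differs from $v^b$ by a function of $t$. After adding a smooth function of $t$, we may assume that $v=v^b$ near $t=b$, for $b\in\{0,T\}$. Then
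\[
R=-v_t+\tfrac12|D_xv|^2-f(x,\bar m)
\]
is smooth and vanishes on $\partial Q_T$. Hence $|R|\leq C_2\,t(T-t)$ for some $C_2$. Define
\[
u_0=v-\sg C_2\int_t^Ts(T-s)\,ds,\qquad B_0=\bar m\,(-D_xv,1).
\]
Then $\dv B_0=0$, and
\[
-\partial_tu_0+\tfrac12|D_xu_0|^2=f(x,\bar m)-\sg\big(C_2\,t(T-t)-\sg R\big).
\]
The expression in parentheses is non-negative and vanishes on $\partial Q_T$. By \eqref{range} and $f_m<0$, we have $(x,Du_0)\in\cD$, and \eqref{subsol} holds with $h=\sg\log(\mm(x,Du_0)/\bar m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
Apply Lemma \ref{lem:subsol} with $G_0=0$ and $G_T=g(\cdot,m_T(\cdot))$, and then Proposition \ref{prop:iterate}, both with $\epsilon/2$ in place of $\epsilon$. The resulting pair $(u,m)$ solves \eqref{mfg} and satisfies \eqref{approx}. Different choices of $m_T$ give different solutions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonunique}]
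There is $m_*$ at which $f'<0$ and $(mf')'\neq0$. Otherwise, $mf'$ would be a negative constant on a component of $\{f'<0\}$. That component could have no endpoint in $(0,\infty)$, so $f$ would equal $a-b\log m$.

Let $\tilde\theta$ be a smooth, nowhere vanishing function on $(0,\infty)$, equal to $\theta$ near $m_*$ and constant outside a compact set. Integrating $m\tilde\chi'=\tilde\theta\tilde\chi$ and $m\tilde f'=-\tilde\chi$ from $m_*$, we obtain a coupling $\tilde f$ that satisfies (F) and equals $f$ near $m_*$. For $\eta>0$, set
\[
h=\eta\,t(T-t),\qquad B_0=m_*\e,\qquad u_0(t)=g(m_*)+\int_t^T\tilde f\big(m_*\exp(\sg h(s))\big)\,ds .
\]
This is a subsolution for $\tilde f$. If $\eta$ is small, Proposition \ref{prop:iterate} gives a solution whose density is uniformly as close to $m_*$ as we wish. It is therefore a solution for $f$ as well. Its initial value $u(\cdot,0)=u_0(0)$ is strictly monotone in $\eta$, so these solutions are distinct.
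\end{proof}

\begin{rem}
For $f=-m^r$, \eqref{wave} is the equation of compressible potential flow. Since $G_0$ is arbitrary in Lemma \ref{lem:subsol}, the proof also shows that its Cauchy problem has infinitely many $C^{1,\alpha}$ solutions on $[0,T]$, for all smooth data with positive density and all $d\geq2$. No energy inequality is claimed for them.
\end{rem}

\section{Weak solutions}\label{sec:weak}

We now let $d\geq1$, and assume that $H$ satisfies (H).

\begin{defn}\label{def:weak}
A pair $(u,m)\in W^{1,\infty}(Q_T)\times L^\infty(Q_T)$, with $m\geq0$, is a weak solution of \eqref{mfg} if, for some $m_T\in L^\infty(\T)$, the following hold.
\begin{enumerate}
\item[(i)] $-u_t+H(D_xu)\leq f(x,m)$ a.e., with equality a.e.\ in $\{m>0\}$.
\item[(ii)] For every $\phi\in W^{1,\infty}(Q_T)$,
\[
\iint_{Q_T}m\big(\phi_t-DH(D_xu)\cdot D_x\phi\big)=\int_{\T}\big(m_T\phi(\cdot,T)-m_0\phi(\cdot,0)\big).
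\]
\item[(iii)] $u(\cdot,T)=g(\cdot,m_T)$.
\end{enumerate}
\end{defn}

By (ii), $m$ has a weakly continuous representative in time, with $m(\cdot,0)=m_0$ and $m(\cdot,T)=m_T$. The choice $\phi=u$ gives the usual energy identity, so such a pair is also a weak solution in the sense of \cite[Def.~5.1]{Mu}.

We call $(x,X)$, with $X=(q,B)\in\R^{2n}$, an \emph{exact state} if $B=m(-DH(p),1)$ for some $m\geq0$, and $-s+H(p)\leq f(x,m)$, with equality if $m>0$. We look for pairs with $\dv B=0$ whose states $(x,Du,B)$ are exact a.e. The following lemma is a version of the standard Baire category argument.

\begin{lem}\label{lem:baire}
Let $\cK,\cU\subset\T\times\R^{2n}$, with $\cK$ compact and $\cU$ open and bounded. Assume that every point of $\cU$ lies on an open segment $\{x\}\times(X^-,X^+)\subset\cU$ such that
\begin{equation}\label{seg}
(x,X^\pm)\in\cK,\qquad (q^+-q^-)\cdot(B^+-B^-)=0 .
\end{equation}
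Let $(u_0,B_0)\in C^1(\QT)\times C(\QT)$, and let $\cO\subset Q_T$ be open. Assume that $(x,Du_0,B_0)$ belongs to $\cU$ in $\cO$, and to $\cK$ in $Q_T\setminus\cO$. Then $(Du_0,B_0)$ is a weak $L^2$ limit of fields $(Du,B)$ such that
\[
(x,Du,B)\in\cK\ \text{a.e.},\qquad u=u_0\text{ on }\partial Q_T,\qquad \iint_{Q_T}(B-B_0)\cdot D\phi=0\ \text{ for all }\phi\in W^{1,\infty}(Q_T).
\]
\end{lem}

\begin{proof}
Let $\mathcal X_0$ consist of the fields $(Du_0+Dw,B_0+b)$, with $w,b\in C_c^\infty(\cO)$ and $\dv b=0$, whose states lie in $\cU$ throughout $\cO$. Its weak $L^2$ closure $\mathcal X$ is compact and metrizable, and its elements have the last two required properties. The functional $\iint|X|^2$ is lower semicontinuous on $\mathcal X$, so its points of continuity are dense. It suffices to show that such a point has its states in $\cK$ a.e. Write $\mathsf d_X(z)=\operatorname{dist}((x,X(z)),\cK)$.

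We claim that every $X\in\mathcal X_0$ is the weak limit of fields $X_\lambda\in\mathcal X_0$ with
\begin{equation}\label{gain}
\liminf_{\lambda\to\infty}\iint|X_\lambda-X|^2\geq\frac1{64}\iint\mathsf d_X^2 .
\end{equation}
Indeed, let $z_0\in\cO$ satisfy $\mathsf d_X(z_0)>0$, and write $X(z_0)=\sigma X^++(1-\sigma)X^-$, with $0<\sigma<1$ and $X^\pm$ as in \eqref{seg}. Set
\[
\hat X=(\hat q,\hat B)=\tfrac12\min(\sigma,1-\sigma)(X^+-X^-),
\]
so that $|\hat X|\geq\frac12\mathsf d_X(z_0)$. By \eqref{seg}, there is a unit vector $\xi\perp\hat B$ such that $\hat q$ is a multiple of $\xi$. On a small ball centered at $z_0$, take a cutoff $0\leq\psi\leq1$ that equals $1$ on half of its volume, and set
\[
w=\frac{\hat q\cdot\xi}\lambda\,\psi\sin(\lambda\xi\cdot z),\qquad b=\frac1\lambda\dv\big(\psi\sin(\lambda\xi\cdot z)(\hat B\otimes\xi-\xi\otimes\hat B)\big).
\]
Then $(Dw,b)-\psi\hat X\cos(\lambda\xi\cdot z)\to0$ uniformly as $\lambda\to\infty$. If the ball is small and $\lambda$ is large, the perturbed states stay in $\cU$, and the limit of $\iint|(Dw,b)|^2$ is at least $\frac1{32}$ of the integral of $\mathsf d_X^2$ over the ball. By Vitali's theorem, finitely many disjoint balls of this kind carry half of $\iint\mathsf d_X^2$. This proves \eqref{gain}.

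Now let $X$ be a point of continuity. Every sequence in $\mathcal X$ that converges weakly to $X$ converges strongly. Take $X^k\in\mathcal X_0$ converging to $X$. By \eqref{gain} and a diagonal choice, there are $\tilde X^k\in\mathcal X_0$, also converging to $X$, with $\iint|\tilde X^k-X^k|^2\geq\frac1{64}\iint\mathsf d_{X^k}^2-\frac1k$. Hence $\mathsf d_{X^k}\to0$ in $L^2$, and $\mathsf d_X=0$ a.e.
\end{proof}

In part (i) of Theorem \ref{thm:weak}, the segments join a dense cluster to the vacuum. In part (ii), they join two increasing branches of the coupling.

\begin{proof}[Proof of Theorem \ref{thm:weak}(i)]
Fix $y_0<\min_{\T\times[0,M_0]}f$. For $y\leq y_0$, let $M(x,y)>M_0$ be the solution of $f(x,M)=y$. It is continuous, and tends to $\infty$ uniformly in $x$ as $y\to-\infty$.

Given $(x,q,B)$, with $B=m(v,1)$ and $m>0$, define $q^+=(p^+,s^+)$ and $y$ by
\[
DH(p^+)=-v,\qquad (q^+-q)\cdot(v,1)=0,\qquad y=-s^++H(p^+).
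\]
If $y<y_0$ and $\sigma:=m/M(x,y)<1$, set also
\[
B^+=M(x,y)(v,1),\qquad q^-=\frac{q-\sigma q^+}{1-\sigma},\qquad B^-=0 .
\]
For $R>0$, let $\cU$ be the open bounded set defined by
\[
m>0,\qquad y<y_0,\qquad \sigma<1,\qquad -s^-+H(p^-)<y_0,\qquad |q^\pm|,|B^+|<R .
\]
On $\cU$ we have $X=\sigma X^++(1-\sigma)X^-$ and $(q^+-q^-)\cdot B^+=0$. The quantities $v$ and $q\cdot(v,1)$ are constant along the open segment $(X^-,X^+)$. Hence so are $q^+$, $y$ and $q^-$, and the segment lies in $\cU$. The closure $\cK$ of the set of endpoints $(x,X^\pm)$ is compact and consists of exact states.

Choose $\bar m$ as in \eqref{mbar}, with $m_0$ and $m_T$ in place of $\rho^0$ and $\rho^T$, within $\epsilon/2$ of $\mu$. Let $\phi$ be the zero-mean solution of $-\Delta_x\phi=\bar m_t$, and set
\[
B_0=(D_x\phi,\bar m),\qquad u_0=g(x,m_T(x))-k(T-t).
\]
Then $\dv B_0=0$. At the states $(x,Du_0,B_0)$, the difference $q^+-q$ is bounded independently of $k$. As $k\to\infty$, it follows that $y\to-\infty$, $\sigma\to0$ and $-s^-+H(p^-)\to-\infty$, uniformly on $\QT$. These states therefore lie in $\cU$ if $k$, and then $R$, are large.

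Lemma \ref{lem:baire}, with $\cO=Q_T$, yields weak solutions with terminal density $m_T$, whose densities converge weakly to $\bar m$. Their fluxes are uniformly bounded, so the densities are equi-Lipschitz in time for $\mathbf d_1$. The convergence is thus uniform in $t$, which gives \eqref{approx}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak}(ii)]
\textbf{Step 1. A monotone coupling.} For $y\in\R$, let $m^+(y)$ be the largest solution of $F(m)=y$. Either $F'(m^+(y))>0$, in which case $m^+$ is smooth near $y$ with positive derivative, or $m^+(y)$ is a local minimum of $F$. The second case occurs at finitely many levels $y_i$.

Let $a_i=\lim_{y\uparrow y_i}m^+(y)$, so that $a_i<m^+(y_i)$. We have $F(a_i)=y_i$ and $F\geq y_i$ on $[a_i,\infty)$, while $F<y_i$ at points approaching $a_i$ from the left. Hence $a_i$ is not a strict local extremum, and by non-degeneracy $F'(a_i)>0$. For small $\eta>0$, the left branch therefore continues smoothly to a solution $m^-(y)<m^+(y)$ of $F(m)=y$, with positive derivative, on $[y_i,y_i+3\eta]$. We take $\eta$ so small that these intervals are disjoint.

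Let $\sigma_i$ be a smooth non-decreasing function that equals $0$ for $y\leq y_i+\eta$, equals $1$ for $y\geq y_i+2\eta$, and lies strictly between $0$ and $1$ otherwise. Define
\[
\rho=(1-\sigma_i)m^-+\sigma_im^+\ \text{ on }[y_i,y_i+3\eta],\qquad \rho=m^+\ \text{ elsewhere}.
\]
Then $\rho:\R\to(0,\infty)$ is a smooth bijection with $\rho'>0$, and $\tilde F=\rho^{-1}$ equals $F$ near $0$ and near $\infty$. Theorem \ref{thm:munoz} provides a classical solution $(u_0,\bar m)$ for the coupling $V+\tilde F$. Set
\[
B_0=\bar m\,(-DH(D_xu_0),1),\qquad \cO_i=\{z\in Q_T:\ y_i+\eta<\tilde F(\bar m)<y_i+2\eta\},\qquad \cO=\bigcup_i\cO_i .
\]
Outside $\cO$ we have $F(\bar m)=\tilde F(\bar m)$, so the states $(x,Du_0,B_0)$ are exact there.

\textbf{Step 2. The open set.} Fix $i$. Write $y=-s+H(p)-V(x)$ and $W=(-DH(p),1)$, and let $A^\pm(x,q)=m^\pm(y)W$ for $y_i<y<y_i+3\eta$. Choose a bounded open set $\mathcal V\subset\T\times\R^n$ that contains the values of $(x,Du_0)$ on $\cO_i$, and on whose closure $y_i<y<y_i+3\eta$. For $r>0$, let $\cU_i$ be the union of the open segments $\{x\}\times(X^-,X^+)$ for which
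\[
X^\pm=(q^\pm,A^\pm(x,q^\pm)),\qquad (x,q^\pm)\in\mathcal V,\qquad |q^+-q^-|<r,\qquad (q^+-q^-)\cdot(B^+-B^-)=0 .
\]
Taking $q^+=q^-=Du_0$ shows that $(x,Du_0,B_0)\in\cU_i$ in $\cO_i$.

We check that $\cU_i$ is open for small $r$. A point $(x,q,B)$ belongs to $\cU_i$ when there are $\xi\in\R^n$ and $\sigma\in(0,1)$ such that $q^+=q+(1-\sigma)\xi$ and $q^-=q-\sigma\xi$ satisfy the open conditions above, and
\[
\sigma A^+(x,q^+)+(1-\sigma)A^-(x,q^-)=B,\qquad \xi\cdot\big(A^+(x,q^+)-A^-(x,q^-)\big)=0 .
\]
The derivative of the first left-hand side in $\xi$ is $\sigma(1-\sigma)(D_qA^+(x,q^+)-D_qA^-(x,q^-))$. Hence the Jacobian determinant of this system in $(\xi,\sigma)$ equals $(\sigma(1-\sigma))^{n-1}$ times
\[
\det\begin{pmatrix}D_qA^+-D_qA^-&A^+-A^-\\(A^+-A^-)^T&0\end{pmatrix}(x,q^-)+o(1)\qquad\text{as }r\to0,
\]
uniformly in $\sigma$ and on $\overline{\mathcal V}$. Now $A^+-A^-=(m^+-m^-)W$, and
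\[
D_qA^\pm=-(m^\pm)'(y)\,W\otimes W-m^\pm(y)\begin{pmatrix}D^2H(p)&0\\0&0\end{pmatrix}.
\]
Since $W^\perp$ is a graph over the $p$ variables, $D_qA^+-D_qA^-$ is negative definite on $W^\perp$. The bordered determinant therefore does not vanish on $\overline{\mathcal V}$. For small $r$, the implicit function theorem shows that $\cU_i$ is open.

\textbf{Step 3. Conclusion.} Let $\cU=\bigcup_i\cU_i$. Let $\cK$ be the closure of the set formed by all the endpoints $(x,X^\pm)$ and by the states $(x,Du_0,B_0)$ outside $\cO$. It is compact, its densities are bounded away from zero, and it consists of exact states. Lemma \ref{lem:baire} gives a weak solution with terminal density $\bar m(\cdot,T)$.
\end{proof}

\end{document}
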